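\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,hyperref}

\theoremstyle{plain}
\newtheorem{theoremlet}{Theorem}
\renewcommand{\thetheoremlet}{\Alph{theoremlet}}
\newtheorem{corollarylet}[theoremlet]{Corollary}
\newtheorem{lemmalet}[theoremlet]{Lemma}
\newtheorem*{KOST}{$KO$--Stability Theorem}
\newtheorem*{remarknonum}{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{keylemma}[lemma]{Key Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\D}{\mathcal{D}}

\begin{document}
\title{Diffeomorphism Stability and Regular Primes}
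\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Gromov--Hausdorff convergent sequence of closed Riemannian
$n$--manifolds $M_i$ with sectional curvature and volume bounded below and
diameter bounded above. It is now known that the $M_i$ are eventually PL
homeomorphic, but need not be eventually diffeomorphic.

We prove that Perelman's homeomorphisms eventually preserve the stable tangent
bundle if $n\leq 23$. In these dimensions the integral Pontryagin classes
therefore stabilize, and the products $M_i\times S^{n+1}$ are eventually
diffeomorphic. In higher dimensions the tangent bundle is preserved up to
torsion at irregular primes. For spin manifolds of any dimension, the
fundamental class in real $K$--homology stabilizes. Nothing is assumed about
the singularities of the limit.
\end{abstract}

\maketitle

Write $\mathcal{M}(n,k,v,D)$ for the collection of closed connected Riemannian
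$n$--manifolds $M$ that satisfy
\[
\sec M\geq k,\qquad \vol M\geq v>0,\qquad \operatorname{diam}M\leq D.
\]
Throughout, $n\geq 3$, and $\{M_i\}\subset\mathcal{M}(n,k,v,D)$ converges to $X$
in the Gromov--Hausdorff topology. By Perelman's Stability Theorem
(\cite{Per1}, \cite{Kap}), after finitely many terms are dropped there are
homeomorphisms $h_i:X\to M_i$ that are Gromov--Hausdorff approximations with
errors tending to $0$. We fix any such $h_i$ and put
\[
f_{ij}=h_j\circ h_i^{-1}:M_i\longrightarrow M_j .
\]

Grove and Wilhelm asked whether the $M_i$ are eventually diffeomorphic
\cite{GW}. Kuwae, Machigashira and Shioya proved that they are when every point
of $X$ is almost Euclidean \cite{KMS}. Pro and Wilhelm allowed singularities
along Riemannian manifolds of codimension at most three \cite{PW1}, and later
treated dimension four \cite{PW2}. Recently Galaz-Garc\'{\i}a, Qian, Tadman and
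Tuschmann showed that the answer is negative in every dimension $n\geq 7$
\cite{GQTT}. On the other hand, Ge, Qian and Tuschmann proved that the $M_i$ are
always eventually PL homeomorphic, and hence diffeomorphic if $n\leq 6$
\cite{GQT}. They report an independent announcement of this by Chambers, Pro and
Wilhelm. These results leave open the following.

\medskip
\noindent\textbf{Question.} \emph{Does the limit remember anything about the
smooth structures of the $M_i$ beyond their PL type?}
\medskip

The first thing to ask about is the tangent bundle. Milnor showed that neither
it nor the integral Pontryagin classes are PL invariants \cite{Mil}. Our main
result is that they are nevertheless stable, with a possible exception that
begins in dimension $24$.

Let $N_s$ be the absolute value of the numerator of $B_{2s}/2s$, where $B_{2s}$
is the Bernoulli number. Thus
\[
N_1=\cdots=N_5=1,\qquad N_6=691,\qquad N_7=1,\qquad N_8=3617 .
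\]
The primes that divide some $N_s$ are Kummer's irregular primes.

\begin{theoremlet}\label{tangent}
For all large $i$ and $j$, the class
\[
\xi_{ij}=f_{ij}^{*}TM_j-TM_i\in\widetilde{KO}(M_i)
\]
has finite order, and every prime factor of its order divides some $N_s$ with
$4s\leq n$. In particular, $\xi_{ij}$ vanishes at $2$ and at every regular
prime, and $\xi_{ij}=0$ if $n\leq 23$.
\end{theoremlet}

That $\xi_{ij}$ has finite order already follows from Novikov's theorem. The
content of Theorem \ref{tangent} is the control of the torsion. It recovers the
conclusion that Grove and Wilhelm asked for, at the cost of a sphere factor.

\begin{corollarylet}\label{product}
For $n\leq 23$ there is an $\varepsilon(n,k,v,D)>0$ with the following property.
If $M,N\in\mathcal{M}(n,k,v,D)$ are at Gromov--Hausdorff distance less than
$\varepsilon$, then some homeomorphism $M\to N$ preserves the stable tangent
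bundle, and hence all integral Pontryagin classes. Moreover, $M\times S^{l}$ is
diffeomorphic to $N\times S^{l}$ for every $l\geq n+1$.
\end{corollarylet}

Our second result has no exceptional primes. A closed spin manifold $M$ has an
Atiyah--Bott--Shapiro fundamental class $[M]\in KO_n(M)$ \cite{ABS}. Spin
structures are transported by homeomorphisms, but $[M]$ depends on the smooth
structure. For instance, its image in $KO_n(\mathrm{pt})$ is the invariant
$\alpha(M)$, which is nonzero for certain exotic spheres \cite{Hit}.

\begin{theoremlet}\label{spin}
Suppose that $X$ is spin, and transport a spin structure to the $M_i$ by the
$h_i$. Then $(f_{ij})_{*}[M_i]=[M_j]$ for all large $i$ and $j$. In particular,
$\alpha(M_i)$ is eventually constant.
\end{theoremlet}

Combining this with \cite{GL} and \cite{Sto}, we see that if $X$ is simply
connected and $n\geq5$, then either almost all of the $M_i$ admit positive
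scalar curvature or almost none do.

Say that two manifolds \emph{share a limit} if both occur infinitely often in a
sequence $\{M_i\}$ as above.

\medskip
\noindent\textbf{Examples.} \emph{A homotopy sphere with $\alpha\neq0$ is PL
homeomorphic to the standard sphere, but by Theorem \ref{spin} the two do not
share a limit.}

\emph{The lens space $L=S^9/\Z_7$ with all weights equal has $p_2(L)\neq0$, and
it is PL homeomorphic to a smooth manifold $L'$ with $p_2(L')=0$ (see Section
\ref{seven section}). By Theorem \ref{tangent}, $L$ and $L'$ do not share a
limit, even after taking connected sums with homotopy spheres.}
\medskip

The last example belongs to a range in which Theorem \ref{tangent} is the only
obstruction. The smoothings of the PL manifold underlying $M$ are classified up
to concordance by the finite group $[M,PL/O]$ \cite{HM}. For $n\leq10$ its
$7$--primary part is $H^7(M;\Z/7)$. Let $M_u$ be the smoothing that corresponds
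to a class $u$ in this subgroup.

\begin{theoremlet}\label{seven}
Let $M$ be a closed connected spin manifold of dimension $7\leq n\leq10$, and
let $u\in H^7(M;\Z/7)$. The following are equivalent.
\begin{enumerate}
\item $M$ and $M_u$ share a limit in such a way that the $f_{ij}$ are homotopic
to the identity.
\item $p_2(M_u)=p_2(M)$.
\item $u$ is the reduction of an integral class.
\end{enumerate}
\end{theoremlet}

We deduce Theorem \ref{tangent} from a version of Theorem \ref{spin} that does
not require $X$ to be spin. Let $W\to X$ be the pullback by $h_1$ of a normal
bundle of $M_1$ of positive rank. Let $P$ be the unit sphere bundle of
$W\oplus\R$, and put $m=\dim P$. The topological manifold $P$ is spin, and we
fix a spin structure on it.

\begin{KOST}
For large $i$ there are smooth Euclidean vector bundles $W_i\to M_i$ and
isomorphisms $W\to W_i$ covering $h_i$ with the following property. Let $P_i$ be
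the unit sphere bundle of $W_i\oplus\R$, let $H_i:P\to P_i$ be the induced
homeomorphism, and transport the spin structure by $H_i$. Then
\[
(H_i^{-1})_{*}[P_i]\in KO_m(P)
\]
is eventually constant. If $X$ is spin, the same holds with $P=X$, $P_i=M_i$ and
$H_i=h_i$.
\end{KOST}

The last sentence is Theorem \ref{spin}. To get from fundamental classes to
tangent bundles we use the cannibalistic classes $\rho^{q}$ of Bott and Adams.
If $\nu$ is a spin bundle of rank $8r$ with Thom class $U$, they are defined by
$\psi^qU=\rho^q(\nu)U$. They turn sums into products, and so extend to virtual
bundles once $q$ is inverted. The next lemma is a consequence of Adams's
computations.

\begin{lemmalet}\label{adams}
Let $Y$ be a finite complex of dimension at most $n$, and let $\xi$ be a virtual
spin bundle of rank $0$ over $Y$. Suppose that $\rho^q(\xi)=1$ in $KO(Y)[1/q]$
for all odd $q$. Then $\xi$ has finite order, and every prime factor of its
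order divides some $N_s$ with $4s\leq n$.
\end{lemmalet}

\begin{proof}
Fix a prime $p$ that divides no $N_s$ with $4s\leq n$. Take $q=3$ if $p=2$.
Otherwise let $q$ be an odd generator of $(\Z/p^2)^{\times}$. After localizing
at $p$, the operation $\rho^q$ is represented by a map $B\Spin\to
B\Spin_{\otimes}$ \cite[Chapter V]{May}. The target is the $3$--connected cover
of the space representing $1+\widetilde{KO}$. By \cite[\S5]{Ad}, this map acts
on $\pi_{4s}$ as multiplication by
\[
\pm\frac12\,(q^{2s}-1)\,\frac{B_{2s}}{2s}.
\]
We check that this is a $p$--adic unit when $4s\leq n$.
\begin{itemize}
\item If $p$ is odd and $p-1$ divides $2s$, the factors $q^{2s}-1$ and
$B_{2s}/2s$ have valuations $1+v_p(2s)$ and $-1-v_p(2s)$.
\item If $p=2$, they have valuations $2+v_2(2s)$ and $-1-v_2(2s)$.
\item If $p-1$ does not divide $2s$, then $q^{2s}-1$ is a unit, and $B_{2s}/2s$
is a $p$--adic integer whose numerator is prime to $p$.
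\end{itemize}
The remaining homotopy groups of $B\Spin$ are generated by the composites of the
generators of $\pi_{8t}$ with $\eta$ and $\eta^2$. So $\rho^q$ is an isomorphism
on $\pi_r$ for all $r\leq n$, and it induces a bijection on homotopy classes of
maps from $Y$.

The map $[Y,B\Spin]\to[Y,BO]$ is injective, because every class in $H^1(Y;\Z/2)$
is induced by a map $Y\to SO$. Hence $\xi$ vanishes in $KO(Y)_{(p)}$. This holds
for all $p$ outside the stated finite set, and $KO(Y)$ is finitely generated.
\end{proof}

Now let $i$ and $j$ be large, and put $F=H_j\circ H_i^{-1}$. Let $\nu_i$ and
$\nu_j$ be normal bundles of $P_i$ and $P_j$ of the same large rank $8r$. By
Atiyah duality \cite{At}, the dual of $F^{-1}$ is the map of Thom spaces induced
by a fiber homotopy equivalence $\nu_i\to\nu_j$ that covers $F$. The same
duality matches Thom classes with fundamental classes. So by the $KO$--Stability
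Theorem, this map pulls the Thom class of $\nu_j$ back to that of $\nu_i$.
Applying $\psi^q$ gives
\[
\rho^q(\nu_i)=F^{*}\rho^q(\nu_j).
\]
The $\R$ summand provides a section $M_i\to P_i$, along which $\nu_i-F^{*}\nu_j$
restricts to $\xi_{ij}$. Thus $\xi_{ij}$ is spin and $\rho^q(\xi_{ij})=1$.
Theorem \ref{tangent} now follows from Lemma \ref{adams}.

The first assertion of Corollary \ref{product} follows from Gromov's
precompactness theorem, by interleaving a sequence of putative counterexamples.
The second is an argument of Mazur \cite{Maz}. Homotope the homeomorphism to an
embedding of $M$ in the interior of $N\times D^{l+1}$. Its normal bundle is
stably trivial and has rank greater than $n$, so it is trivial. Homeomorphisms
are simple homotopy equivalences \cite{Cha}, so the complement of a tubular
neighborhood is an $s$--cobordism. Hence $M\times D^{l+1}$ and $N\times D^{l+1}$
are diffeomorphic, and so are their boundaries.

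It remains to prove the $KO$--Stability Theorem and Theorem \ref{seven}. The
class $[P_i]$ is represented by the Dirac operator, and we show that these
operators converge. The difficulty is that the spin connections are bounded only
in $L^1$, so they cannot be passed to the limit term by term. We avoid this by
comparing two members of the sequence directly. Since eigenspinors are bounded,
every error is a difference of metrics multiplied by a derivative.
Semiconcavity prevents the derivatives from concentrating where the metrics
differ. The main steps are as follows.

\medskip
\noindent
\begin{tabular}{|l|p{9.6cm}|}
\hline
\textbf{Key Lemma \ref{key}} & estimates the error terms in charts common to all
of the $P_i$.\\ \hline
\textbf{Lemma \ref{signs}} & shows that the transition functions of the spinor
bundles converge.\\ \hline
\textbf{Proposition \ref{complete}} & shows that limits of eigenspinors span all
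spinor fields on the limit.\\ \hline
\textbf{Proposition \ref{orthogonal}} & shows that the limiting operator does not
depend on the subsequence.\\ \hline
\textbf{Section \ref{KO section}} & assembles all of the operators into one
Kasparov module.\\ \hline
\end{tabular}
\medskip

Theorem \ref{seven} is proved in Section \ref{seven section}. Conventions are
collected in the appendix.

\begin{remarknonum}
Charts made of averaged distance functions come from \cite{OS}, and they are
used in \cite{KMS} and \cite{PW1}. The $L^1$ bound on derivatives of the metric
is the idea behind Perelman's DC calculus \cite{Per2}. Our notion of convergence
of Hilbert spaces is that of Kuwae and Shioya \cite{KS}. Lott studied limits of
Dirac operators under two-sided curvature bounds \cite{Lo}. Under our
hypotheses, convergence of the spectrum of the Hodge Laplacian was recently
proved in \cite{Hodge}; see also \cite{BiLip}. Deducing the invariance of
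characteristic classes from that of a $K$--homology class follows Sullivan and
Teleman \cite{ST}. They used the signature operator, whose class does not depend
on the smooth structure.
\end{remarknonum}

\begin{remarknonum}
We do not know whether the irregular primes can be removed from Theorem
\ref{tangent}. They enter only through Lemma \ref{adams}, where they cannot be
avoided. Nor do we decide, beyond Theorem \ref{seven}, whether PL homeomorphic
manifolds that satisfy the conclusions above must share a limit.
\end{remarknonum}

\section{Calculus at Regular Points}

A point of $X$ is \emph{regular} if its tangent cone is $\R^n$, and $\Sing X$
is the set of all other points. We use three facts from \cite{BGP} and
\cite{OS}.
\begin{itemize}
\item The volume measures of the $M_i$ converge weakly to $\mathcal{H}^n$.
\item Since $X$ has no boundary, $\Sing X$ has Hausdorff dimension at most
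$n-2$.
\item Every $x\in X$ is joined to almost every point by a unique segment.
\end{itemize}

\subsection{Averaged Distance Functions}

\begin{definition}
A \emph{basic function} is a function of the form
\[
u(x)=\frac12\int_X d(x,z)^2\,w(z)\,d\mathcal{H}^n(z),
\]
where $w\geq0$ is continuous.
\end{definition}

Basic functions separate points, and they are closed under addition. At a
regular point $x$, the first variation formula and dominated convergence show
that $u$ has the linear differential
\[
d_xu=-\int_X\langle\log_xz,\cdot\,\rangle\, w(z)\,d\mathcal{H}^n(z).
\]
Apply the same definition on $M_i$ with weight $w\circ h_i^{-1}$, and smooth the
result by Riemannian convolution \cite{GrWu}. By Hessian comparison, this gives
smooth functions $u_i$ with
\begin{equation}\label{lifts}
u_i\circ h_i\to u\ \text{ uniformly},\qquad |\nabla u_i|\leq C,\qquad
\Hess u_i\leq Cg_i .
\end{equation}
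We call such functions \emph{lifts} of $u$. The norm of a nonnegative symmetric
form is at most its trace, so
\begin{equation}\label{hess}
|\Hess u_i|\leq C-\Delta u_i,\qquad\text{and hence}\qquad
\int_{M_i}|\Hess u_i|\leq C .
\end{equation}

The next lemma is standard for semiconcave functions. Compare
\cite[Lemma 1.3.4]{Pet} and \cite[Lemma 2.1]{GQT}.

\begin{lemma}\label{gram}
Let $u$ and $u'$ be basic functions. If $x_i\to x$ and $x$ is regular, then
\[
\langle\nabla u_i,\nabla u'_i\rangle(x_i)\longrightarrow
\langle d_xu,d_xu'\rangle .
\]
\end{lemma}

\begin{proof}
By polarization it is enough to show that $|\nabla u_i|(x_i)\to|d_xu|$. Let
$y\neq x$ and $y_i\to y$. By (\ref{lifts}),
\[
u_i(y_i)-u_i(x_i)\leq|\nabla u_i|(x_i)\,d(x_i,y_i)+Cd(x_i,y_i)^2 .
\]
Let $i\to\infty$, and then let $y$ approach $x$ in the direction of $d_xu$. This
gives $\liminf|\nabla u_i|(x_i)\geq|d_xu|$.

For the other inequality, let $y_i$ be the point at time $t$ on the unit speed
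geodesic from $x_i$ in the direction of steepest descent. Then
\[
t|\nabla u_i|(x_i)\leq u_i(x_i)-u_i(y_i)+Ct^2 .
\]
Every limit $y$ of the $y_i$ has $d(x,y)\leq t$, so
$u(x)-u(y)\leq t|d_xu|+o(t)$. Now let $i\to\infty$ and then $t\to0$.
\end{proof}

Since the sequence $x_i$ is arbitrary, the inner product in Lemma \ref{gram} is
as close as we like to its limit on a ball of fixed small radius about $h_i(x)$,
for all large $i$.

\subsection{Cutting Out Singular Points}

\begin{lemma}\label{cutoff}
Let $K\subset\Sing X$ be compact, and let $\varepsilon>0$. There are a
neighborhood $U$ of $K$ and uniformly Lipschitz functions $\chi_i:M_i\to[0,1]$
such that, for large $i$,
\[
\chi_i=1\ \text{ on }h_i(U)\qquad\text{and}\qquad
\int_{M_i}\bigl(\chi_i+|\nabla\chi_i|\bigr)\leq\varepsilon .
\]
Moreover, for every basic function $u$,
\[
\int_{h_i(U)}\bigl(1+|\Hess u_i|\bigr)\leq C(u)\,\varepsilon .
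\]
\end{lemma}

\begin{proof}
Since $\mathcal{H}^{n-1}(K)=0$, we can cover $K$ by finitely many balls
$B(x_l,r_l)$ with $\sum r_l^{n-1}$ as small as we like. Let $U$ be their union.
Let $\chi_i$ be the truncation to $[0,1]$ of
\[
\max_l\bigl(3-d(h_i(x_l),\cdot)/r_l\bigr).
\]
By Bishop's inequality, $\int(\chi_i+|\nabla\chi_i|)\leq C\sum r_l^{n-1}$. By
(\ref{hess}),
\[
\int\chi_i|\Hess u_i|\leq C\int\chi_i+\int\langle\nabla\chi_i,\nabla u_i\rangle
\leq C\varepsilon .\qedhere
\]
\end{proof}

\subsection{Common Charts}

\begin{lemma}\label{charts}
For each regular $x$ there are basic functions $u^1,\dots,u^n$ and an open ball
$O\subset\R^n$ with the following properties. For large $i$, the map
$(u^1_i,\dots,u_i^n)$ has a smooth inverse $\theta_i:O\to M_i$. The $\theta_i$
are uniformly bi-Lipschitz, and $h_i^{-1}\circ\theta_i$ converges uniformly to
an open embedding $\theta:O\to X$ whose image contains $x$.
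\end{lemma}

\begin{proof}
Directions of unique segments are dense in the unit sphere at $x$.
Concentrating the weights near the endpoints of such segments, we find basic
functions $u^0,\dots,u^n$ and numbers $\lambda_a>0$ such that
$d_xu^1,\dots,d_xu^n$ is a basis and $\sum_{a=0}^n\lambda_ad_xu^a=0$.

By Lemma \ref{gram}, there is a $c>0$ with the following property. Given
$\varepsilon>0$, there is an $r>0$ such that on $B(h_i(x),3r)$, for large $i$,
\begin{itemize}
\item $\nabla u_i^1,\dots,\nabla u_i^n$ are independent,
\item every unit vector $\zeta$ has $\langle\nabla u_i^a,\zeta\rangle\leq-2c$
for some $a\geq0$, and
\item $|\sum_{a=0}^n\lambda_a\nabla u_i^a|\leq\varepsilon$.
\end{itemize}
Take $\varepsilon=\lambda_0c/2$, and let $y,y'\in B(h_i(x),r)$. If $r$ is small,
the second property and (\ref{lifts}) give an index $a$ with
$u_i^a(y')-u_i^a(y)\leq-c\,d(y,y')$. If $a=0$, the third property gives
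\[
\sum_{a=1}^n\lambda_a\bigl(u_i^a(y')-u_i^a(y)\bigr)\geq
\frac{\lambda_0c}{2}\,d(y,y') .
\]
In either case $(u_i^1,\dots,u_i^n)$ is uniformly bi-Lipschitz on $B(h_i(x),r)$.
It is also a local diffeomorphism, so its image contains a ball of fixed radius
about the image of $h_i(x)$. The remaining assertions follow by passing to the
limit and using invariance of domain.
\end{proof}

\section{Spinors on the Limit}

We treat the sphere bundles $P_i$. The case $P_i=M_i$ is obtained by omitting
the fibers throughout.

\subsection{Metrics on the Sphere Bundles}

By the Stone--Weierstrass theorem, polynomials in basic functions are dense in
$C(X)$. Approximating a classifying map, we may therefore assume that
$W=\Phi^{*}\widehat W$. Here $\Phi:X\to\R^L$ is a tuple of basic functions, and
$\widehat W$ is a smooth subbundle of a trivial Euclidean bundle over a
neighborhood of $\Phi(X)$. Give $\widehat W$ the induced connection.

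Let $\Phi_i$ be a lift of $\Phi$, and put $W_i=\Phi_i^{*}\widehat W$. Parallel
transport from $\Phi(x)$ to $\Phi_i(h_i(x))$ along line segments defines the
isomorphism $W\to W_i$, and hence $H_i$. Give $P_i$ the connection metric with
unit round fibers.

\begin{lemma}\label{geometry}
For all large $i$ and all $0<t\leq1$, the following hold on $P_i$. The scalar
curvature is at least $-C$. Balls of radius $t$ have volume at most $Ct^m$. The
scalar heat kernel at time $t$ is at most $Ct^{-m/2}$.
\end{lemma}

\begin{proof}
The fibers are totally geodesic, and the curvature of $W_i$ is at most
$C|d\Phi_i|^2\leq C$. So the first assertion follows from O'Neill's formula.

Trivialize $\widehat W$ over finitely many fixed balls that cover $\Phi(X)$.
This covers $P_i$ by a bounded number of open sets, each uniformly bi-Lipschitz
to an open subset of $M_i\times S^{m-n}$. There is a subordinate partition of
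unity that is uniformly Lipschitz. The manifolds $M_i\times S^{m-n}$ have
uniform lower bounds on Ricci curvature and volume and a uniform upper bound on
diameter. So they satisfy uniform upper volume bounds and a uniform Nash
inequality. Both pass to $P_i$, and the Nash inequality gives the heat kernel
bound (see \cite{SC}).
\end{proof}

Call a point of $P$ regular if it lies over a regular point of $X$. Shrink the
charts of Lemma \ref{charts} so that $\widehat W$ is trivialized over their
images, and multiply them by charts of the fiber. We obtain a countable family
of charts
\[
\theta^\alpha:O_\alpha\to P,\qquad\theta_i^\alpha:O_\alpha\to P_i,
\]
where $O_\alpha\subset\R^m$ is bounded and convex, and $\theta_i^\alpha$ is
defined for $i\geq i(\alpha)$. The $\theta^\alpha$ cover the preimage of an open
set $\Omega\subset X$ that contains all regular points. We orient them
positively. Then $\theta^\alpha_i$ is positively oriented for large $i$, because
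$H_i^{-1}\circ\theta_i^\alpha\to\theta^\alpha$ uniformly. Almost every point of
$O_\alpha$ is mapped to a regular point.

Let $G_i=G_i^\alpha$ be the matrix of the metric of $P_i$ in the chart $\alpha$,
and let $\tau_i=(\theta_i^\beta)^{-1}\circ\theta_i^\alpha$ be a transition map.
The $G_i$ are uniformly positive definite and bounded. The $\tau_i$ are locally
uniformly bi-Lipschitz and converge locally uniformly.

In the coordinates $u^1_i,\dots,u_i^n$ on $M_i$ we have
\[
g_i^{ab}=\langle\nabla u_i^a,\nabla u_i^b\rangle\qquad\text{and}\qquad
\partial_av_i=(g_i)_{ab}\langle\nabla v_i,\nabla u_i^b\rangle
\]
for any smooth function $v_i$. So $G_i$ and $D\tau_i$ are fixed smooth functions
of the fiber coordinates, the values of finitely many lifts, and the inner
products of their gradients. This has two consequences.

\begin{enumerate}
\item[(G1)] If $z_i\to z$ and $\theta^\alpha(z)$ is regular, then $G_i(z_i)$
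converges to a limit $G(z)$ that depends only on $z$. The same is true of
$D\tau_i(z_i)$ on overlaps. This follows from Lemma \ref{gram}.
\item[(G2)] $|\partial G_i|\leq C(1+\sum|\Hess u_i|)$, where the sum runs over
finitely many basic functions. So $\partial G_i$ is bounded in $L^1$ by
(\ref{hess}).
\end{enumerate}

\begin{keylemma}\label{key}
For every compact $O'\subset O_\alpha$,
\[
\lim_{i,j\to\infty}\int_{O'}|G_i-G_j|\,
\bigl(1+|\partial G_i|+|\partial G_j|\bigr)=0 .
\]
\end{keylemma}

\begin{proof}
Fix $\delta,\varepsilon>0$. Let $K'\subset O'$ be the set of limits of sequences
$z_l\in O'$ with $|G_{i_l}-G_{j_l}|(z_l)\geq\delta$ and $i_l,j_l\to\infty$. This
set is compact. By (G1), its image $K$ in $X$ lies in $\Sing X$. Let $U$ be the
neighborhood of $K$ given by Lemma \ref{cutoff}. Choose a neighborhood $U'$ of
$K'$ in $O'$ whose closure is mapped into $U$.

For large $i$ and $j$ we have $|G_i-G_j|<\delta$ on $O'\setminus U'$. By (G2),
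this set contributes at most $C\delta$. For large $i$, the set
$\theta_i^\alpha(U')$ lies over $h_i(U)$. So by (G2) and Lemma \ref{cutoff},
$U'$ contributes at most $C\varepsilon$.
\end{proof}

\subsection{Matching the Spin Structures}

Let $\mathbb{S}_i\to P_i$ be the real spinor bundle with fiber the Clifford
algebra $\Cl_m$. It is graded and carries a right action of $\Cl_m$. Let $\D_i$
be its $\Cl_m$--linear Dirac operator \cite[II.7]{LM}.

In each chart we use the orthonormal frame given by the columns of $G_i^{-1/2}$.
Either of its two spin lifts trivializes $\mathbb{S}_i$. On an overlap the two
frames differ by a function $R_i^{\beta\alpha}$ with values in $SO(m)$, which
converges in the sense of (G1). The trivializations differ by a lift
$s_i^{\beta\alpha}$ of $R_i^{\beta\alpha}$ to $\Spin(m)$.

\begin{lemma}\label{signs}
The spin lifts of the frames can be chosen so that $s_i^{\beta\alpha}$ converges
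at every regular point of every overlap.
\end{lemma}

\begin{proof}
Form a graph whose vertices are the charts, with an edge $e=(\alpha,\beta,p)$
for each regular point $p$ of an overlap. For each edge fix a lift $s(e)$ of the
limit of $R_i^{\beta\alpha}$ at $p$. By (G1), for large $i$ there is a sign
$\epsilon_i(e)$ such that $s_i^{\beta\alpha}$ is close to $\epsilon_i(e)s(e)$ on
a fixed small ball about $H_i(p)$.

We claim that the product of the $\epsilon_i(e)$ around any cycle is eventually
constant. Granting this, choose the lifts so that $\epsilon_i(e)$ is eventually
$1$ on each edge of a spanning forest. Then every $\epsilon_i(e)$ is eventually
constant, and the lemma follows.

To prove the claim, recall how a homeomorphism transports a spin structure. A
spin structure assigns a sign to each framed loop. The inclusion of $SO(m)$ into
the degree one self-maps of $S^{m-1}$ is an isomorphism on $\pi_1$. So this sign
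depends only on the induced fiber homotopy trivialization of the punctured
neighborhoods of the points of the loop. In this form the sign makes sense on
$P$, and $H_i$ preserves it.

Given a cycle, choose a loop $\gamma$ in $P$ that runs through its charts in
order and pauses at each of its points $p$. Put $\gamma_i=H_i\circ\gamma$ and
$x_i^\alpha=(\theta_i^\alpha)^{-1}$. For $y$ near $\gamma_i(t)$, write
\[
\Delta^\alpha_i(t,y)=x_i^\alpha(y)-x_i^\alpha(\gamma_i(t)).
\]
We define maps $\kappa_i(t,y)\in\R^m$ as follows. While $\gamma$ travels in the
chart $\alpha$, set $\kappa_i=\Delta_i^\alpha$. During the pause at an edge
$(\alpha,\beta,p)$, let $T$ be the limit of $D\tau_i$ at $p$. First pass from
$\Delta_i^\alpha$ to $T\Delta_i^\alpha$ along a fixed path in $GL^{+}(m,\R)$.
Then interpolate linearly from $T\Delta_i^\alpha$ to $\Delta_i^\beta$.

By (G1), $D\tau_i$ is close to $T$ on a fixed small ball. So on a fixed
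neighborhood of $\gamma_i(t)$, for all large $i$, the map $\kappa_i(t,\cdot)$ is
a local diffeomorphism and
\[
|\kappa_i(t,y)|\geq c\,d(y,\gamma_i(t)).
\]
Its derivative at $y=\gamma_i(t)$ frames $\gamma_i$. The sign of this framed
loop is $\prod\epsilon_i(e)$ times a sign independent of $i$.

On the other hand, the maps $\kappa_i(t,H_i(\cdot))$ converge uniformly, and the
limit satisfies the same lower bound. On a fixed small sphere bundle about
$\gamma$, they are therefore linearly homotopic to their limit through maps that
omit $0$. So the trivializations they define are eventually homotopic, and the
sign is eventually constant.
\end{proof}

\subsection{The Limiting Hilbert Space}

Let $s^{\beta\alpha}$ be the almost everywhere limit of $s_i^{\beta\alpha}$. The
densities $\sqrt{\det G^\alpha}\,dz$ agree on overlaps, because each is the
limit of the volume measures of the $P_i$. Let $\mathcal{E}_\infty$ be the
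Hilbert space of square integrable families $\psi^\alpha:O_\alpha\to\Cl_m$ that
are related on overlaps by the $s^{\beta\alpha}$. Like
$\mathcal{E}_i=L^2(P_i;\mathbb{S}_i)$, it is a graded right $\Cl_m$--module.

\begin{definition}\label{convergence}
A sequence $\psi_i\in\mathcal{E}_i$ \emph{converges} to
$\psi\in\mathcal{E}_\infty$ if $\psi_i^\alpha\to\psi^\alpha$ in
$L^2_{\mathrm{loc}}(O_\alpha)$ for every $\alpha$, and
$\|\psi_i\|\to\|\psi\|$.
\end{definition}

A smooth compactly supported function $O_\alpha\to\Cl_m$ defines an element
$\eta\in\mathcal{E}_\infty$ and, for large $i$, a smooth section $\eta_i$. By
Lemma \ref{signs} and dominated convergence, $\eta_i\to\eta$. We call finite
sums of such elements \emph{test sections}. They are dense in
$\mathcal{E}_\infty$. Approximating by test sections shows that every element of
$\mathcal{E}_\infty$ is a limit, that sums of convergent sequences converge, and
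that inner products of convergent sequences converge.

\begin{lemma}\label{bounded}
Suppose that $\sup_i\|\psi_i\|_{L^\infty}<\infty$ and that each $\psi_i^\alpha$
converges in $L^1_{\mathrm{loc}}$. Then $\psi_i$ converges.
\end{lemma}

\begin{proof}
The local limits satisfy the transition rule, since the $s_i^{\beta\alpha}$
converge almost everywhere and the $\tau_i$ are uniformly bi-Lipschitz and
converge uniformly. Apply Lemma \ref{cutoff} to $X\setminus\Omega$. It shows
that finitely many compact pieces of charts cover all of $P_i$ except for a set
of arbitrarily small volume. So the norms converge.
\end{proof}

\section{Convergence of the Dirac Operators}

In a chart, the spin connection and the Dirac operator of a metric $G$ have the
form
\begin{equation}\label{local}
\begin{aligned}
\nabla_\mu\psi&=\partial_\mu\psi+a_\mu(G)[\partial G]\,\psi,\\
\D_G\psi&=\sigma^\mu(G)\,\partial_\mu\psi+b(G)[\partial G]\,\psi .
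\end{aligned}
\end{equation}
The coefficients are universal smooth functions of $G$, and the brackets
indicate linear dependence on $\partial G$.

\subsection{Uniform Estimates}

\begin{lemma}\label{estimates}
\noindent\emph{1.} The number of eigenvalues of $\D_i$ in $[-\Lambda,\Lambda]$
is at most $C(\Lambda)$. Each corresponding unit eigenspinor satisfies
\[
\|\psi\|_{L^\infty}+\|\nabla\psi\|_{L^2}\leq C(\Lambda).
\]

\noindent\emph{2.} Let $F$ be a Schwartz function whose Fourier transform is
supported in $[-1,1]$. Then for $0<t\leq1$,
\[
\|F(t\D_i)\|_{L^\infty\to L^\infty}\leq C(F).
\]
\end{lemma}

\begin{proof}
The Lichnerowicz formula $\D_i^2=\nabla^{*}\nabla+\frac14\scal$ and Lemma
\ref{geometry} bound $\|\nabla\psi\|_{L^2}$. By the domination principle of
\cite{HSU}, they also give
\[
|e^{-t\D_i^2}\psi|\leq e^{Ct}e^{t\Delta}|\psi|
\]
for every section $\psi$. So the kernel of $e^{-t\D_i^2}$ is at most $Ct^{-m/2}$
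for $t\leq1$. This bounds the heat trace and the sup norms of eigenspinors,
which proves Part 1.

For Part 2 we follow \cite{CGT}. Put
\[
Q=(1+t^2\D_i^2)^{-m}
=\frac{1}{(m-1)!}\int_0^\infty r^{m-1}e^{-r}e^{-rt^2\D_i^2}\,dr .
\]
The kernel bound gives
$\|Q\|_{L^2\to L^\infty}=\|Q\|_{L^1\to L^2}\leq Ct^{-m/2}$. We have
$F(t\D_i)=Q\,\widetilde F(t\D_i)\,Q$, where $\widetilde F(x)=(1+x^2)^{2m}F(x)$
is bounded. So the kernel of $F(t\D_i)$ is at most $Ct^{-m}$. By finite
propagation speed, it is supported within distance $t$ of the diagonal. The
volume bound of Lemma \ref{geometry} completes the proof.
\end{proof}

By (\ref{local}), (G2) and Part 1, unit eigenspinors with bounded eigenvalues
are bounded in $W^{1,1}\cap L^\infty$ in each chart. By Rellich's theorem, a
diagonal argument and Lemma \ref{bounded}, every such sequence has a convergent
subsequence. If the eigenvalues tend to $\lambda$ along the subsequence, we call
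the limit a \emph{$\lambda$--eigenlimit}. Eigenlimits are bounded.

\subsection{No Loss to High Frequencies}

For each $i$ choose an orthonormal eigenbasis $\{\psi_i^l\}_l$ of
$\mathcal{E}_i$, ordered by the absolute values of the eigenvalues
$\lambda_i^l$. Every subsequence has a further subsequence along which, for each
$l$, either $|\lambda_i^l|\to\infty$ or both $\lambda_i^l$ and $\psi_i^l$
converge. We call such a subsequence \emph{good}.

\begin{proposition}\label{complete}
Along a good subsequence, the limits of the $\psi_i^l$ form an orthonormal basis
of $\mathcal{E}_\infty$.
\end{proposition}

\begin{proof}
The limits are orthonormal, so it suffices to show that every test section
$\eta$ lies in their closed span. By (\ref{local}) and (G2),
\[
\|\eta_i\|_{L^\infty}+\|\D_i\eta_i\|_{L^1}\leq C .
\]
Choose $F$ as in Lemma \ref{estimates} with $0\leq F\leq1$ and $F(0)=1$. Choose
$R$ so that $F(x)\leq\frac12$ for $|x|\geq R$. Part 2 of that lemma also applies
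to $F'$, so for $t\leq 1$,
\begin{align*}
\frac12\sum_{|\lambda_i^l|\geq R/t}\langle\eta_i,\psi_i^l\rangle^2
&\leq\langle\eta_i-F(t\D_i)\eta_i,\eta_i\rangle\\
&=-\int_0^t\langle F'(r\D_i)\eta_i,\D_i\eta_i\rangle\,dr\\
&\leq Ct\,\|\eta_i\|_{L^\infty}\|\D_i\eta_i\|_{L^1}\leq Ct .
\end{align*}
Only boundedly many eigenvalues have $|\lambda_i^l|<R/t$. Letting $i\to\infty$,
we find that the squared distance from $\eta$ to the span of the limits is at
most $Ct$. Now let $t\to0$.
\end{proof}

\subsection{Independence of the Subsequence}

\begin{proposition}\label{orthogonal}
Let $\psi$ be a $\lambda$--eigenlimit and $\varphi$ a $\mu$--eigenlimit,
possibly along different subsequences. If $\lambda\neq\mu$, then
$\langle\psi,\varphi\rangle=0$.
\end{proposition}

\begin{proof}
Let $\psi_i\to\psi$ and $\varphi_j\to\varphi$ be the approximating eigenspinors,
with eigenvalues $\lambda_i$ and $\mu_j$. Below, $i$ and $j$ tend to infinity
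along the respective subsequences.

First work in one chart, and regard both spinors as functions on $O_\alpha$. Let
$\rho_i$ be uniformly bounded and uniformly Lipschitz functions, supported in a
fixed compact set $O'$. Write $dv$ for the volume element of $G_i$ and a dot for
its Clifford multiplication. Since $\D_{G_i}$ is formally self-adjoint and
$\D_{G_j}\varphi_j=\mu_j\varphi_j$,
\begin{equation}\label{green}
(\lambda_i-\mu_j)\int\rho_i\langle\psi_i,\varphi_j\rangle\,dv
=\int\langle\psi_i,\nabla\rho_i\cdot\varphi_j\rangle\,dv+E_{ij},
\end{equation}
where
\[
E_{ij}=\int\rho_i\langle\psi_i,(\D_{G_i}-\D_{G_j})\varphi_j\rangle\,dv .
\]
We claim that $E_{ij}\to0$. By (\ref{local}), $\D_{G_i}-\D_{G_j}$ equals
\[
\bigl(\sigma^\nu(G_i)-\sigma^\nu(G_j)\bigr)\partial_\nu
+\bigl(b(G_i)-b(G_j)\bigr)[\partial G_j]
+b(G_i)[\partial(G_i-G_j)] .
\]
In the contribution of the last term, integrate by parts to remove the
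derivative from $G_i-G_j$. The spinors are uniformly bounded, so (\ref{local})
gives
\[
|\partial\psi_i|\leq C(|\nabla\psi_i|+|\partial G_i|),\qquad
|\partial\varphi_j|\leq C(|\nabla\varphi_j|+|\partial G_j|).
\]
Therefore
\[
|E_{ij}|\leq C\int_{O'}|G_i-G_j|\,
\bigl(1+|\partial G_i|+|\partial G_j|+|\nabla\psi_i|+|\nabla\varphi_j|\bigr).
\]
The first three terms tend to $0$ by Key Lemma \ref{key}. The last two tend to
$0$ by the Cauchy--Schwarz inequality, because $G_i-G_j\to0$ in $L^2$. This
proves the claim.

Next choose sections $\widetilde\varphi_i$ of $\mathbb{S}_i$ that converge to
$\varphi$. By truncating their pointwise norms, we may assume that they are
bounded by $\|\varphi\|_{L^\infty}$. In each chart
$\varphi_j-\widetilde\varphi_i\to0$ in $L^2_{\mathrm{loc}}$. So (\ref{green})
holds with $\widetilde\varphi_i$ in place of $\varphi_j$ and $o(1)$ in place of
$E_{ij}$. In this form both integrals are intrinsic to $P_i$.

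Given $\varepsilon>0$, apply Lemma \ref{cutoff} to $X\setminus\Omega$, and pull
the functions $\chi_i$ back to $P_i$. Using bump functions in finitely many
charts, write $1-\chi_i=\sum_\alpha\rho_i^\alpha$ with each $\rho_i^\alpha$ as
above. Summing over $\alpha$ gives
\[
(\lambda-\mu)\int_{P_i}(1-\chi_i)\langle\psi_i,\widetilde\varphi_i\rangle
=-\int_{P_i}\langle\psi_i,\nabla\chi_i\cdot\widetilde\varphi_i\rangle+o(1).
\]
The sup norms of the spinors do not depend on $\varepsilon$. Hence
$|\lambda-\mu|\,|\langle\psi,\varphi\rangle|\leq C\varepsilon$, and
$\varepsilon$ is arbitrary.
\end{proof}

Let $V_\lambda\subset\mathcal{E}_\infty$ be the span of all
$\lambda$--eigenlimits. By Propositions \ref{complete} and \ref{orthogonal},
$\mathcal{E}_\infty$ is the orthogonal sum of the $V_\lambda$. Moreover, along
\emph{every} good subsequence, the limits of those $\psi_i^l$ with
$\lambda_i^l\to\lambda$ form a basis of $V_\lambda$.

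Define $\D_\infty$ to be $\lambda$ on $V_\lambda$. This operator is
self-adjoint, and it has compact resolvent by Lemma \ref{estimates}. It is odd
and $\Cl_m$--linear because the $\D_i$ are. Since every subsequence contains a
good one, we have proved the following.

\begin{proposition}\label{spectral}
Let $I$ be a compact interval whose endpoints are not eigenvalues of
$\D_\infty$. Let $\Pi_i$ be the spectral projection of $\D_i$ for $I$. Then
$\operatorname{rank}\Pi_i=\operatorname{rank}\Pi_\infty$ for all large $i$, and
$\Pi_i\psi_i\to\Pi_\infty\psi$ whenever $\psi_i\to\psi$.
\end{proposition}

\section{Establishing the $KO$--Stability Theorem}\label{KO section}

We use real Kasparov theory \cite{Kas}. Fix a smooth odd function $\beta$ such
that $\beta'$ is a Schwartz function and $\beta(\pm\infty)=\pm1$. The operator
$\beta(\D_i)$ on $\mathcal{E}_i$, with the multiplication action of $C(P_i)$,
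represents
\[
[P_i]\in KKO(C(P_i),\Cl_m)=KO_m(P_i).
\]
This is the analytic description of the fundamental class (see \cite{HR} and
\cite{BHS}).

Let $\mathbb{N}^{+}=\mathbb{N}\cup\{\infty\}$. The families
$(\psi_i)_{i\in\mathbb{N}^{+}}$ with $\psi_i\to\psi_\infty$ form a countably
generated graded Hilbert module $\mathcal{E}$ over
$C(\mathbb{N}^{+})\otimes\Cl_m$. A function $a\in C(P)$ acts on $\mathcal{E}$ as
multiplication by $a\circ H_i^{-1}$ at $i$ and by $a$ at $\infty$. For a
function $F$, write $F(\D)$ for the family $F(\D_i)$, $i\in\mathbb{N}^{+}$.

\begin{proposition}\label{module}
The operator $\beta(\D)$ makes $\mathcal{E}$ a Kasparov module for the pair
$\bigl(C(P),\,C(\mathbb{N}^{+})\otimes\Cl_m\bigr)$.
\end{proposition}

\begin{proof}
Note first that a family of compact operators on the $\mathcal{E}_i$ whose norms
tend to $0$, extended by $0$ at $\infty$, is compact on $\mathcal{E}$.

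Let $\Pi_i$ be as in Proposition \ref{spectral}. Approximate an orthonormal
basis of the range of $\Pi_\infty$ by convergent sequences, apply $\Pi_i$, and
orthonormalize. This produces convergent sequences that form an orthonormal
basis of the range of $\Pi_i$ for all large $i$. So the family $\Pi_i$ is a
compact operator on $\mathcal{E}$.

Every $F\in C_0(\R)$ is a uniform limit of step functions subordinate to such
intervals $I$. Hence $F(\D)$ is compact. The ranges of these compact operators
span a dense submodule, so $\beta(\D)$ preserves $\mathcal{E}$. It is odd and
self-adjoint, and $1-\beta(\D)^2$ is compact.

It remains to show that $[\beta(\D),a]$ is compact. We use the argument of Baaj
and Julg \cite{BJ}. By the Stone--Weierstrass theorem, we may assume that $a$ is
a polynomial in basic functions and in the linear coordinates of the trivial
bundle containing $W\oplus\R$. Then $a$ has smooth lifts $a_i$ on $P_i$ with
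$|\nabla a_i|\leq C$ and $a_i\circ H_i\to a$ uniformly. By the first paragraph,
we may replace $a\circ H_i^{-1}$ by $a_i$.

Since $\|[\D_i,a_i]\|\leq C$ and $\beta'$ has an integrable Fourier transform,
Duhamel's formula gives
\[
\|[\beta(\D_i/R),a_i]\|\leq C/R .
\]
The same bound holds at $\infty$ by continuity. But $\beta(\D)-\beta(\D/R)$ is
compact. So $[\beta(\D),a]$ is within $C/R$ of a compact operator for every
$R$.
\end{proof}

\begin{proof}[Proof of the $KO$--Stability Theorem]
Proposition \ref{module} gives a class
\[
\omega\in KKO\bigl(C(P),\,C(\mathbb{N}^{+})\otimes\Cl_m\bigr)
\]
whose evaluation at $i$ is $(H_i^{-1})_{*}[P_i]$. The space $P$ is homeomorphic
to a finite complex, so the functor $KKO(C(P),\cdot\,)$ commutes with countable
inductive limits. Indeed, for a point this is the continuity of $K$--theory, and
the general case follows by induction over cells and the five lemma.

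The algebra $C(\mathbb{N}^{+})$ is the inductive limit of the subalgebras
$A_{i_0}$ of functions that are constant for $i\geq i_0$. So $\omega$ comes from
$A_{i_0}\otimes\Cl_m$ for some $i_0$. The evaluations at all $i\geq i_0$ agree
on $A_{i_0}$, and the theorem follows.
\end{proof}

This completes the proofs of Theorems \ref{tangent} and \ref{spin} and of
Corollary \ref{product}.

\section{Sharpness at the Prime Seven}\label{seven section}

The space $PL/O$ is $6$--connected, and its homotopy groups in degrees $7$, $8$,
$9$ and $10$ have orders $28$, $2$, $8$ and $6$ (\cite{HM}, \cite{KM}). This
gives the description of the $7$--primary smoothings in the introduction.

At the prime $7$, the map $\pi_8(BO)\to\pi_8(BPL)$ is multiplication by $7$, up
to a unit. The class $p_2$ takes the value $\pm6$ on a generator of
$\pi_8(BO)$. Therefore
\begin{equation}\label{p2}
p_2(M_u)-p_2(M)=c\,\delta u,
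\end{equation}
where $\delta:H^7(M;\Z/7)\to H^8(M;\Z)$ is the Bockstein and $c$ is prime to
$7$. This is the phenomenon that Milnor found in \cite[\S9]{Mil}.

For the lens space $L$ of the introduction, $\delta$ is an isomorphism onto
$H^8(L;\Z)=\Z/7$. The total Pontryagin class is $(1+x^2)^5$, where $x$ generates
$H^2(L;\Z)$. So $p_2(L)=10x^4\neq0$, and by (\ref{p2}) some $L'=L_u$ has
$p_2(L')=0$.

To construct shared limits we use the following result.

\begin{proposition}[{\cite[Proposition 4.2]{GQTT}}]\label{disks}
There are diffeomorphisms $\phi_0=\mathrm{id},\phi_1,\dots,\phi_{27}$ of $S^6$
that represent all the oriented homotopy $7$--spheres, and positively curved
metrics on $D^7$ that have the form
\[
dr^2+F(r)^2\phi_l^{*}g_{\mathrm{round}},\qquad l=0,\dots,27,
\]
on a collar of the boundary. The function $F$ does not depend on $l$, and
$F'>0$ at the boundary.
\end{proposition}

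\begin{proof}[Proof of Theorem \ref{seven}]
Theorem \ref{tangent} shows that (1) implies (2), and (\ref{p2}) shows that (2)
implies (3).

Assume (3). The Poincar\'e dual of an integral lift of $u$ has degree
$n-7\leq3$, so it is represented by a closed oriented submanifold $Z\subset M$.
Both $Z$ and $M$ are spin. So the normal bundle of $Z$ is a spin bundle over a
complex of dimension at most $3$, and it is trivial.

Let $M\to S^7$ be the resulting collapse map. Then $u$ is the pullback of an
element of order $7$ in $\pi_7(PL/O)$, represented by some $\phi_l$.
Equivalently, $M_u$ is obtained from $M$ by removing $Z\times D^7$ and regluing
it by $\mathrm{id}\times\phi_l$.

Positivity of the curvature in Proposition \ref{disks} gives $F''<0$ and $F'<1$.
Extend $F$ to a smooth concave function that is eventually linear, with slope
$c\in(0,1)$. This yields complete nonnegatively curved manifolds $E_0$ and
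$E_l$. Outside compact sets, both are isometric to the complement of a ball in
the cone $ds^2+c^2s^2g_{\mathrm{round}}$.

Choose a metric on $M\setminus Z$ that equals
$g_Z+ds^2+c^2s^2g_{\mathrm{round}}$ near $Z$, and let $X$ be its completion. For
small $t$, replace a neighborhood of $Z$ by the corresponding part of
$Z\times tE_0$ or of $Z\times tE_l$. We obtain smooth metrics on $M$ and on
$M_u$, with a lower curvature bound that is independent of $t$. Both families
converge to $X$ as $t\to0$, without collapse. The homeomorphisms that are the
identity outside the shrinking neighborhoods and radial inside them are
Gromov--Hausdorff approximations. This proves (1).
\end{proof}

\section{Appendix: Conventions and Notations}

\begin{enumerate}
\item For $x_i\in M_i$, the notation $x_i\to x$ means $h_i^{-1}(x_i)\to x$.
\item A \emph{segment} is a minimizing geodesic. The vector $\log_xz\in T_xX$
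has the direction and length of a segment from $x$ to $z$.
\item The letters $C$ and $c$ denote positive constants that do not depend on
$i$ or $j$. They may depend on the charts and basic functions under discussion.
\item We use $\Delta=\operatorname{tr}\Hess$.
\item The symbol $\partial$ denotes coordinate derivatives, and $\nabla\psi$ is
the covariant derivative of a spinor on its own manifold.
\item For $t>0$, the space $tE$ is $E$ with all distances multiplied by $t$.
\item All $C^{*}$--algebras and Hilbert spaces are real.
\end{enumerate}

\end{document}
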